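\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}\newcommand{\cS}{\mathcal S}\newcommand{\su}{\mathsf u}\newcommand{\sT}{\mathsf T}
\newcommand{\pa}{\partial}\newcommand{\na}{\nabla}\newcommand{\ve}{\varepsilon}\newcommand{\ph}{\varphi}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}\newcommand{\tr}{\operatorname{tr}}\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bna}{\boldsymbol\nabla}
\newcommand{\bdiv}{\operatorname{\mathbf{div}}}\newcommand{\bcurl}{\operatorname{\mathbf{curl}}}
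\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\texttt{#1}}

\title{\textbf{\textsc{A layered convex integration scheme and the\\ local energy inequality in $C^{1/3-}$}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this work, we construct weak solutions of the three-dimensional incompressible Euler equations which are H\"older continuous with every exponent below $1/3$ and satisfy the local energy inequality strictly. Under this constraint the known H\"older range was $\beta<1/7$, and the full range $\beta<1/3$ had been reached only on the $L^3$ scale. We also determine all Duchon--Robert distributions of such solutions: they are exactly the distributions belonging to every H\"older space of negative order. The main new ingredients are a shear flow which changes its direction of oscillation by reconnection, and a control argument which makes the new Reynolds stress do no work on the new velocity increment to leading order.
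\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The H\"older-based strong Onsager conjecture}

We study weak solutions on $[0,T]\times\T^3$, where $\T=\R/\Z$, of the incompressible Euler equations
\begin{equation}\label{euler}
\pa_tu+\div(u\otimes u)+\na p=0\,,\qquad \div u=0\,.
\end{equation}
To every such $u\in L^3$ one attaches the Duchon--Robert distribution $D[u]$, defined by
\begin{equation}\label{DR}
\pa_t\left(\tfrac12|u|^2\right)+\div\left(\left(\tfrac12|u|^2+p\right)u\right)=-D[u]\,.
\end{equation}
The \emph{local energy inequality} is the condition $D[u]\ge0$. It is inherited by strong $L^3$ limits of suitable Navier--Stokes solutions as the viscosity vanishes \cite{DR}.

Onsager \cite{On} predicted that the H\"older exponent $1/3$ separates conservative from dissipative flows. Above this exponent the energy is conserved \cite{CET}, and in fact $D[u]=0$ \cite{DR}. Below it, non-conservative solutions were constructed by Isett \cite{Is18}, using the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS13}. Solutions with decreasing total energy followed in \cite{BDSV}, a single solution with all exponents below $1/3$ in \cite{Is24}, and intermittent solutions in \cite{NV}. These constructions do not control the sign of $D[u]$. The version of Onsager's prediction which takes the sign into account is the following; see \cite{Is22,DK}.

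\begin{conjecture}[\bf H\"older-based strong Onsager conjecture]
For every $\beta<1/3$ there is a weak solution $u\in C^\beta([0,T]\times\T^3)$ of \eqref{euler} with $D[u]\ge0$ and $D[u]\not\equiv0$.
\end{conjecture}

Bounded solutions of this kind were found in \cite{DS10}. Isett \cite{Is22} treated $\beta<1/15$, and De Lellis and Kwon \cite{DK} treated $\beta<1/7$. To our knowledge the latter range has not been enlarged; see \cite{MQ} for a recent account. Giri, Kwon, and Novack \cite{GKN24,GKN26} proved the $L^3$-based analogue of the conjecture. For each $\beta<1/3$ they obtained solutions in $C^0_t(B^\beta_{3,\infty}\cap L^{\frac1{1-3\beta}})$, by an intermittent scheme which gives no $L^\infty$ bound.

We prove the conjecture, and identify every $D[u]$ that can occur. Write $C^{1/3-}=\bigcap_{\beta<1/3}C^\beta([0,T]\times\T^3)$.

\begin{definition}[\bf The class $C^{0-}$]\label{def:C0}
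A distribution $E$ on $(0,T)\times\T^3$ belongs to $C^{0-}$ if for each $r\in(0,1]$ it can be written as
\begin{equation}\label{C0}
E=f^r+\pa_ta^r+\div b^r\,,\qquad \|f^r\|_\infty+r^{-1}\|a^r\|_\infty+r^{-1}\|b^r\|_\infty\le\omega(r)\,,
\end{equation}
where $\omega\geq1$ is non-increasing and $r^\gamma\omega(r)$ is bounded for every $\gamma>0$.
\end{definition}

This is the usual description by frequency truncation of the space-time class $\bigcap_{\gamma>0}B^{-\gamma}_{\infty,\infty}$. It contains $L^\infty$, as well as some singular measures.

\begin{theorem}[\bf Dissipation and local energy inequality in $C^{1/3-}$]\label{thm:main}
Let $T>0$. A distribution $E$ on $(0,T)\times\T^3$ equals $D[u]$ for some weak solution $u\in C^{1/3-}$ of \eqref{euler} if and only if $E\in C^{0-}$. In particular, there is a weak solution $u\in C^{1/3-}$ with $D[u]\equiv1$.
\end{theorem}

The new part is the existence statement. The necessity of the condition is essentially due to De Rosa, Drivas, Inversi, and Isett \cite{DDII}, and we include a short proof along their lines. The solution with $D[u]\equiv1$ belongs to all the spaces in the main theorem of \cite{GKN24,GKN26} at once.

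\begin{theorem}[\bf Non-uniqueness]\label{thm:nu}
For every $E\in C^{0-}$ there are weak solutions $u_\sigma\in C^{1/3-}$, $\sigma\in[0,1]$, which coincide for $t\le T/4$ and satisfy $D[u_\sigma]=E+\sigma\mathbf 1_{\{t>T/2\}}$. Hence the local energy inequality does not imply uniqueness in $C^{1/3-}$.
\end{theorem}

\begin{remark}[\bf The endpoint]
The exponent $1/3$ cannot be exceeded when $D[u]\ne0$. Isett's original formulation \cite[Conjecture 1]{Is22} asks for the endpoint class $L^\infty_tC^{1/3}_x$, and we do not reach it.
\end{remark}

\subsection{The layered scheme}

Suppose that an approximate solution varies on unit scales, and that we add a wave $w$ of amplitude $1$ and frequency $\lambda$. With Onsager scaling the new Reynolds stress $R'$ has size $\lambda^{-1}$. The next wave then has amplitude $\lambda^{-1/2}$, so its cubic self-interaction can cancel an energy current of size $\lambda^{-3/2}$. However, the work $R':\na w$ has size $1$ and frequency $\lambda$, and it leaves a current of size $\lambda^{-1}$. Intermittent waves can carry a larger current, which is what \cite{GKN26} exploits. We instead arrange that $R':\na w$ vanishes to leading order.

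At each time our increment is a single shear flow $w\approx G(t,x,Z)$, where $Z$ is a rapidly oscillating function which labels the layers. The polarization of this flow is rotated periodically in time, and the rotation is produced by a stress orthogonal to the shear. The phases in $Z$ are deformed by the flow and must be renewed. We cannot switch the wave off to do so, since its energy has nowhere to go. Instead we reconnect the layers, turning $Z$ from a function of one phase into a function of another while preserving its distribution. The function $Z$ is only Lipschitz, but mollifying it at relative scale $\lambda^{-1/2}$ costs exactly the admissible current $\lambda^{-3/2}$.

The profile $G$ must then solve a system of hydrostatic type (compare \cite{Br}) with a stress which does no work. We solve this system to high order by linearizing around the periodic rotation, in the spirit of Coron's return method \cite{Co}.

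\subsection{Toolkit}

The relaxed energy equation with a current comes from \cite{Is22,DK}. The use of fast temporal oscillations together with a corrector for the mean flow comes from \cite{CL,GR}. Mollification along the flow and the parametrix for the divergence go back to \cite{Is17}, and material derivatives of singular integrals were studied in \cite{Is23}. The vector field which rotates a square is that of Depauw \cite{De}; see \cite{ACM} for changes of topology in mixing. We measure all derivatives in a Gevrey norm, so that a loss of derivatives costs only a constant. The only outside results we use are the Schauder estimates and the bound $Cp$ for the norm of $\na^2\Delta^{-1}$ on $L^p(\T^3)$, $2\le p<\infty$.

\subsection{Guide to the paper}

Section~\ref{s:ind} states two inductive propositions and deduces the theorems. The second proposition, which regularizes the dissipation, is proved in section~\ref{s:moll}. The first is proved in sections~\ref{s:blocks}--\ref{s:err}, using the tools collected in appendix~\ref{s:app}.

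\section{Inductive propositions and proofs of main theorems}\label{s:ind}

\subsection{General notations}

We set $(\na v)_{ij}=\pa_jv_i$ and $D_t=\pa_t+v\cdot\na$, and take norms of tensors componentwise. A \emph{frame} $\X$ is a finite family of first order differential operators. For a word $I$ of length $|I|\ge0$, let $X_I$ be the corresponding composition of elements of $\X$, and set
\[
\|F\|_\X=\sup_I\frac{\|X_IF\|_\infty}{(|I|!)^2}\,,\qquad
\X(v,\ell,\delta)=\left\{\ell\pa_1,\ \ell\pa_2,\ \ell\pa_3,\ \ell\delta^{-1}D_t\right\}.
\]
Here $\ell$ is a length and $\delta$ a velocity. The norm does not increase when $\ell$ and $\ell/\delta$ decrease. ``Gevrey'' always means Gevrey of order two. The operator $\Delta^{-1}$ annihilates constants and returns functions of mean zero.

\subsection{Relaxed equations}

A \emph{relaxed solution with dissipation $E$} is a smooth tuple $(v,p,R,\ph)$ on $\T\times\T^3$, with $R$ symmetric and $v(t,\cdot)$ of mean zero, such that
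\begin{equation}\label{rel}
D_tv+\na p+\div R=0\,,\qquad\div v=0\,,\qquad
\tfrac12D_t\tr R+R:\na v+\div\ph=-E\,.
\end{equation}
Given the first two equations, the third is equivalent to
\begin{equation}\label{cons}
\tfrac12\pa_t\left(|v|^2+\tr R\right)+\div\left(\left(\tfrac12|v|^2+\tfrac12\tr R+p\right)v+Rv+\ph\right)=-E\,.
\end{equation}
In particular $E$ has space-time mean zero. The solution is \emph{$(\ell,\delta)$-bounded} if, with $\X=\X(v,\ell,\delta)$,
\[
\|\na v\|_\X\le\delta/\ell\,,\qquad\|R\|_\X\le\delta^2\,,\qquad\|\ph\|_\X\le\delta^3\,.
\]

\subsection{Inductive propositions}

\begin{proposition}[\bf Main inductive proposition]\label{prop:main}
For each integer $m\ge20$ there is $\eta_m>0$ with the following property. Let $\eta\le\eta_m$, $\ell$, $\delta$ be powers of $2$ such that $\ell$ and $\ell/\delta$ lie in $[\eta^{m^4},1]$. Let $(v,p,R,\ph)$ be an $(\ell,\delta)$-bounded relaxed solution whose dissipation satisfies $\|E\|_{\X(v,\ell,\delta)}\le\eta^m\delta^3/\ell$. Set
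\[
\ell'=\eta^{3m+2}\ell\,,\qquad\delta'=\eta^{m-2}\delta\,.
\]
Then there is an $(\ell',\delta')$-bounded relaxed solution $(v',p',R',\ph')$ with the same dissipation, such that $\|v'-v\|_\infty\le\eta^{-2}\delta$ and $\|F\|_{\X(v',\ell',\delta')}\le\|F\|_{\X(v,\ell,\delta)}$ for all $F$. Its restriction to a time interval $(-t_1,t_1)$ depends only on the restriction of the data to that interval.
\end{proposition}

\begin{proposition}[\bf Mollification of the dissipation]\label{prop:moll}
There is an absolute constant $C_0\ge1$ with the following property. Let $v$ be smooth and divergence-free with $\|\na v\|_{\X(v,\ell,\delta)}\le\delta/\ell$, and let $f=D_ta+\div b$ with $f,a,b\in L^\infty$. Then there are smooth $\tilde a,\tilde b,\tilde f$ and bounded $a',b'$ such that
\[
\tilde f=D_t\tilde a+\div\tilde b\,,\qquad f-\tilde f=D_ta'+\div b'\,,
\]
and, with $\X=\X(v,\ell/C_0,\delta)$,
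\[
\|\tilde f\|_\X\le C_0\|f\|_\infty\,,\quad
\delta\|\tilde a\|_\X+\|\tilde b\|_\X\le C_0(\delta\|a\|_\infty+\|b\|_\infty)\,,\quad
\delta\|a'\|_\infty+\|b'\|_\infty\le C_0\ell\|f\|_\infty\,.
\]
The output at time $t$ depends only on the data at times within $\ell/\delta$ of $t$.
\end{proposition}

Note that if $(v,p,R,\ph)$ has dissipation $E$, then
\begin{equation}\label{addE}
\left(v,\ p+\tfrac23\tilde a,\ R-\tfrac23\tilde a\,\Id,\ \ph-\tilde b\right)\quad\text{has dissipation}\quad E+\tilde f\,.
\end{equation}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\step{Step 1: Necessity.} Let $u\in C^{1/3-}$ be a weak solution and fix $\beta<1/3$. Then $p\in L^\infty_tC^\beta_x$. Denote spatial mollification at scale $\ell$ by a subscript, and put $w=u-u_\ell$ and $R=(u\otimes u)_\ell-u_\ell\otimes u_\ell$. Write $\frac12|u|^2=\frac12|w|^2+u\cdot u_\ell-\frac12|u_\ell|^2$. Differentiating the last two terms in time by means of the equations for $u$ and $u_\ell$ gives
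\[
-D[u]=\pa_t\tfrac12|w|^2+\div\left(\tfrac12|w|^2u+(p-p_\ell)w\right)+w\otimes w:\na u_\ell-w\cdot\div R\,.
\]
The terms under $\pa_t$ and $\div$ are bounded by $C\ell^{2\beta}$, and the last two terms by $C\ell^{3\beta-1}$. Taking $\ell=r^{3/2}$ proves $D[u]\in C^{0-}$.

\step{Step 2: Reduction to periodic time.} Now let $E\in C^{0-}$. By the symmetry $u\mapsto c\,u(ct,x)$ we may take $T=1/2$. Extend $f^r,b^r$ oddly and $a^r$ evenly in $t$, with period $1$. Testing the extension of $f^r+\pa_ta^r+\div b^r$ against $\zeta$ amounts to testing on $(0,1/2)$ against $\zeta(t)-\zeta(-t)$. This function vanishes at both ends, so it is a $W^{1,1}$ limit of compactly supported test functions. Hence the extension does not depend on $r$, and \eqref{C0} holds on $\T\times\T^3$.

The function $f^1$ has mean zero, so $f^1=\pa_t\int_0^t\!\int_{\T^3}f^1+\div\na\Delta^{-1}f^1$. By \eqref{C0}, every $f^r$ therefore has the form $\pa_ta+\div b$ with $\|a\|_\infty+\|b\|_\infty\le C_\omega$, where $C_\omega\geq 1$ depends only on $\omega$.

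\step{Step 3: Parameters.} Fix a power of two $\delta_0\ge2C_0C_\omega$. Let $\eta(\ell,m)$ be the largest power of $2$ not exceeding $\ell^{1/m^3}$. Choose $\ell^{(m)}\downarrow0$, $m\geq 20$, such that for $\ell\le\ell^{(m)}$ the number $\eta=\eta(\ell,m)$ satisfies
\[
\ell^{2/m^3}\le\eta\le\min\left\{\eta_m,\ (100C_0^2\delta_0)^{-1}\right\},\qquad\omega(\ell^2)\le\eta^{-1}\,.
\]
Fix a power of two $\ell_0\le\ell^{(20)}$. Given $\ell_q$, let $m_q$ be the largest $m$ with $\ell_q\le\ell^{(m)}$, and set
\[
\eta_q=\eta(\ell_q,m_q)\,,\qquad\ell_{q+1}=\eta_q^{3m_q+3}\ell_q\,,\qquad\delta_{q+1}=\eta_q^{m_q-3}\delta_q\,,\qquad\Pi_q=\delta_q^3/\ell_q\,.
\]
Then $m_q\uparrow\infty$, $\ell_q^2\le\ell_{q+1}\le\ell_q/2$, and $\Pi_{q+1}/\Pi_q=\eta_q^{-12}=(\ell_q/\ell_{q+1})^{4/(m_q+1)}$. Since $\Pi_0\ge\ell_0^{-1}$, it follows that
\begin{equation}\label{par}
\Pi_q\ge\ell_q^{-2/m_q}\ge\eta_q^{-m_q^2}\,,\qquad
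\eta_q=\ell_q^{o(1)}\,,\qquad\ell_{q+1}=\ell_q^{1+o(1)}\,,\qquad\delta_q=\ell_q^{1/3-o(1)}\,.
\end{equation}

\step{Step 4: Induction.} We construct $(\ell_q,\delta_q)$-bounded relaxed solutions $(v_q,p_q,R_q,\ph_q)$ with dissipation $E_q$, and bounded $a_q,b_q$, such that
\begin{equation}\label{indhyp}
\begin{gathered}
\|E_q\|_{\X(v_q,\ell_q,\delta_q)}\le\Pi_q^{1/2}\,,\qquad\|v_q\|_\infty\le\Pi_q^{1/4}\,,\\
f^{\ell_q}-E_q=(\pa_t+v_q\cdot\na)a_q+\div b_q\,,\qquad\delta_q\|a_q\|_\infty+\|b_q\|_\infty\le\ell_q\Pi_q^{1/2}\,.
\end{gathered}
\end{equation}
For $q=0$, apply Proposition~\ref{prop:moll} with $v=0$, $f=f^{\ell_0}$, and scales $(C_0\ell_0,\delta_0)$, and then apply \eqref{addE} to the zero solution. The bounds follow from the choice of $\delta_0$ and from $C_0^2\omega(\ell_0)\le\Pi_0^{1/2}$.

Assume \eqref{indhyp} at level $q$, and drop the index $q$ from the parameters. By \eqref{par}, Proposition~\ref{prop:main} applies and gives $(v',p',R',\ph')$, with $\|v'\|_\infty\le2\Pi^{1/4}\le\Pi_{q+1}^{1/4}$. The function $f=f^{\ell_{q+1}}-E_q$ equals $(\pa_t+v'\cdot\na)a+\div b$, where
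\[
a=a_q+a^{\ell_q}-a^{\ell_{q+1}}\,,\qquad
b=b_q-a_q(v'-v_q)+b^{\ell_q}-b^{\ell_{q+1}}-(a^{\ell_q}-a^{\ell_{q+1}})v'\,.
\]
Using $\omega(\ell_{q+1})\le\eta^{-1}$ and \eqref{par}, we find
\[
\|f\|_\infty\le2\Pi^{1/2}\,,\qquad
\delta'\|a\|_\infty+\|b\|_\infty\le\eta^{-3}\ell\,\Pi^{1/2}\le\eta^{m^2/2-3}\delta^3\le\eta\,\delta'^3\,.
\]
Apply Proposition~\ref{prop:moll} to $v'$ and $f$ at the scales $(\ell',\delta')$. Define the solution at level $q+1$ by \eqref{addE}, and set $E_{q+1}=E_q+\tilde f$, $a_{q+1}=a'$, $b_{q+1}=b'$. Since $\ell_{q+1}=\eta\ell'$ and $\delta_{q+1}=\delta'/\eta$, this solution is $(\ell_{q+1},\delta_{q+1})$-bounded. Moreover,
\[
\|E_{q+1}\|_{\X(v',\ell_{q+1},\delta_{q+1})}\le(1+2C_0)\Pi^{1/2}\,,\qquad
\delta_{q+1}\|a'\|_\infty+\|b'\|_\infty\le2C_0\eta^{-2}\ell_{q+1}\Pi^{1/2}\,.
\]
As $\Pi_{q+1}^{1/2}=\eta^{-6}\Pi^{1/2}$, we obtain \eqref{indhyp} at level $q+1$.

\step{Step 5: Convergence.} By \eqref{par}, $\|v_{q+1}-v_q\|_\infty\le\ell_q^{1/3-o(1)}$, so the $v_q$ are uniformly bounded. We have $\|\na v_q\|_\infty\le\ell_q^{-2/3-o(1)}$. Let $\mathbb P$ be the Leray projector. Schauder estimates applied to $\pa_tv_q=-\mathbb P(v_q\cdot\na v_q+\div R_q)$ give the same bound for $\|\pa_tv_q\|_\infty$. By interpolation, $v_q$ converges to a limit $u$ in $C^\beta_{t,x}$ for every $\beta<1/3$.

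Also $R_q,\ph_q\to0$ uniformly. Normalized to have mean zero, $p_q=-\Delta^{-1}\div\div(v_q\otimes v_q+R_q)$ converges in $C^0_tL^2_x$. By \eqref{C0} and \eqref{indhyp}, $E-E_q$ is the space-time divergence of a field which tends to zero uniformly. Passing to the limit in \eqref{rel} and \eqref{cons} shows that $u$ solves \eqref{euler} with $D[u]=E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nu}]
Normalize $T=1/2$ and add $\sigma\mathbf 1_{\{t>1/4\}}$ to each $f^r$. One function $\omega$ serves for all $\sigma$, so we may use the same parameters for all $\sigma$. After reflection, the data agree for $|t|<1/4$. By the locality statements in Propositions~\ref{prop:main} and \ref{prop:moll}, the iteration shortens the interval of agreement by at most $C\sum_q\ell_q/\delta_q\le C\sum_q\ell_q^{2/3}$. This is less than $1/8$ if $\ell_0$ is small.
\end{proof}

\section{Mollification of the dissipation}\label{s:moll}

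\begin{proof}[Proof of Proposition~\ref{prop:moll}]
By scaling, take $\ell=\delta=1$. We denote by $\rho$ Gevrey mollifiers supported in the unit ball.

\step{Step 1: Space.} Convolving in $x$, put $f_1=\rho*f$, $a_1=\rho*a$, and $b_1=\rho*b+\rho*(av)-va_1$. Then $f_1=D_ta_1+\div b_1$, and $f-f_1=\div b'$ with $\|b'\|_\infty\le C\|f\|_\infty$. The commutator in $b_1$ is unchanged when a constant is subtracted from $v$. Hence each $g\in\{f_1,a_1,b_1\}$ satisfies $\|\na^ng\|_\infty\le AC^{n+1}(n!)^2$. Here $A=\|f\|_\infty$ for $f_1$, and $A=\|a\|_\infty+\|b\|_\infty$ for the other two.

\step{Step 2: Along the flow.} Let $\Psi_\sigma$ be the space-time flow of $(1,v)$. For scalars let $g^\sigma=g\circ\Psi_\sigma$ and $\mathcal L=D_t$. For vectors let $g^\sigma=(\na_x\Psi_\sigma)^{-1}g\circ\Psi_\sigma$, where $\na_x\Psi_\sigma$ is the spatial Jacobian matrix, and $\mathcal L=D_t-\na v$. Then $\pa_\sigma g^\sigma=\mathcal Lg^\sigma$. Since the flow preserves volume, $f_1^\sigma=D_ta_1^\sigma+\div b_1^\sigma$.

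Define $\tilde f,\tilde a,\tilde b$ by $\tilde g=\int\rho(\sigma)g^\sigma\,d\sigma$ for $g=f_1,a_1,b_1$. Then $\tilde f=D_t\tilde a+\div\tilde b$. Also $f_1-\tilde f=D_ta'$, where $a'=-\int\rho(\sigma)\int_0^\sigma f_1^{\sigma'}d\sigma'\,d\sigma$ is bounded by $C\|f\|_\infty$.

\step{Step 3: Estimates.} For a spatial derivative $\pa^n$ of order $n$, the Leibniz rule gives
\begin{equation}\label{comm}
D_t\pa^nF=\pa^n\mathcal LF+\sum_{i=0}^n\Big(\text{at most $C\tbinom{n+1}{i+1}$ terms }\pm\pa^i(\na v)\,\pa^{n-i}F\Big)\,.
\end{equation}
For $n\le N$ we have $\binom{n+1}{i+1}\le(N+1)\binom Ni$ and $\sum_i\binom Ni^{-1}\le3$, whence
\begin{equation}\label{binom}
\sum_{i=0}^n\binom{n+1}{i+1}(i!)^2((N-i)!)^2\le3(N+1)(N!)^2\,.
\end{equation}
For fixed $t_1$, the function $F(t,\cdot)=g^{t_1-t}(t,\cdot)$ solves $\mathcal LF=0$ with $F(t_1)=g(t_1)$. By \eqref{comm}, \eqref{binom} with $N=n$, and Gr\"onwall's inequality, $\|\na^nF(t)\|_\infty\le AC^{n+1}e^{C(n+1)|t-t_1|}(n!)^2$. Since $\mathcal L^l\tilde g=(-1)^l\int\rho^{(l)}(\sigma)g^\sigma\,d\sigma$, we get
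\[
\|\na^n\mathcal L^l\tilde g\|_\infty\le AC^{n+l+1}((n+l)!)^2\,.
\]
Finally, \eqref{comm} expresses any $X_I\tilde g$ as a sum of terms
\[
(X_{I_1}\na v)\cdots(X_{I_r}\na v)\,\pa^n\mathcal L^l\tilde g\,,\qquad n+l+\sum_j(|I_j|+1)=|I|\,.
\]
Give such a term the weight $((n+l)!)^2\prod_j(|I_j|!)^2$. By \eqref{binom} with $N=n+l$, one more derivative multiplies the total weight by at most $C(|I|+1)^2$. Thus $\|X_I\tilde g\|_\infty\le AC^{|I|+1}(|I|!)^2$, which is the claim for $C_0$ large.
\end{proof}

\section{Rotating and reconnecting shear layers}\label{s:blocks}

\subsection{Parameters and conventions}\label{ss:conv}

From here on we prove Proposition~\ref{prop:main}. Set
\[
h=\eta^m\,,\qquad\lambda=h^{-2}\,.
\]
An integer $M$ will be taken large depending on $m$, and then $\eta$ small depending on $m$ and $M$. The letter $K$ stands for a quantity $(\log\eta^{-1})^{C(m,M)}$, whose exponent may change from line to line. In a given frame we write
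\[
F=O(A)\quad\text{if}\quad\|X_IF\|_\infty\le AK^{|I|+1}(|I|!)^2\ \text{ for all }I\,.
\]
We write $F\approx F'$ if $F-F'=O(\eta^{M-C(m)})$, with $C(m)$ independent of $M$. The rules for these symbols are in Lemmas~\ref{lem:calc} and \ref{lem:CZ}. Polynomials in a variable $z$ have degree bounded in terms of $M$ and are estimated coefficientwise. We denote the mean over $z\in[-1,1]$ by $\av\cdot$, and the mean over an auxiliary time variable $s\in\T$ by an overline.

We measure lengths in units of $\eta\ell$ and velocities in units of $\delta/\eta$. The periods in space and time become powers of $2$ in $[\eta^{-1},\eta^{-m^4-2}]$; call the spatial one $L$. The hypotheses imply
\begin{equation}\label{hyp}
\na v,\ R,\ \ph=O(\eta)\,,\quad E=O(\eta^2h)\qquad\text{in the frame}\quad\X_1=\{\eta^{-1}\pa_i,\ \eta^{-1}D_t,\ \pa_s\}\,.
\end{equation}
The new scales become $\ell'=\eta h^3$ and $\delta'=h/\eta$. We will construct a relaxed solution with dissipation $E$ such that
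\begin{equation}\label{goal}
v'-v=O(1)\,,\quad\na v'=O(h^{-2})\,,\quad R'=O(h^2)\,,\quad\ph'=O(h^3)
\end{equation}
in the frame $\X_3=\{h^3\pa_i,\ h^2(\pa_t+v'\cdot\na)\}$, and such that functions of $(t,x)$ which are $O(1)$ in $\X_1$ are $O(1)$ in $\X_3$. This suffices. Indeed, the elements of $\X(v',\ell',\delta')$ are those of $\X_3$ multiplied by $\eta$ or $\eta^2$, and $\eta K^2\le1$.

\subsection{The polarization cycle}

Indices $j$ are taken modulo $3$. Define arcs of $\T$ by
\[
I_j=\left(\tfrac j3-\tfrac14,\tfrac j3+\tfrac14\right),\qquad I_j'=\left[\tfrac j3-\tfrac15,\tfrac j3+\tfrac15\right].
\]
Fix a Gevrey function $\theta$ with $\theta=0$ for $s\le-\frac1{12}$ and $\theta=\frac\pi2$ for $s\ge\frac1{12}$, which is affine and non-constant on some interval and satisfies $\int\sin2\theta\,ds=0$. The last condition can be met by letting $\theta$ spend enough time near $-\pi/4$. Define $k:\T\to\mathbb S^2$ by
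\[
k(s)=\cos\theta\left(s-\tfrac j3\right)e_{j+1}+\sin\theta\left(s-\tfrac j3\right)e_{j+2}\qquad(s\in I_j)\,.
\]
These formulas agree on the overlaps, and
\begin{equation}\label{k}
k\cdot e_j=0\ \text{ on }I_j\,,\qquad k=e_{j+2}\ \text{ on }I_j\cap I_{j+1}\,,\qquad\overline{k\otimes k}=\tfrac13\Id\,.
\end{equation}
In the last identity, the off-diagonal entries vanish by the choice of $\theta$, and the diagonal entries agree by cyclic symmetry.

\subsection{Reconnection}

The fast variable is $y\in(\R/4\Z)^3$, with mean $\av\cdot_y$. ``Even'' and ``odd'' refer to $y\mapsto-y$. A function is \emph{adapted} if, for each $j$, it is independent of $y_j$ at all times which lie outside $I_j'$ modulo $1$. We write $\cS$ for the class of functions $f+\div_yg$ with $f,g$ adapted and $O(h)$.

\begin{lemma}[\bf Lipschitz layers]\label{lem:rough}
There are an even Lipschitz function $Z_0(s,y)$ and odd bounded vector fields $B_0,V_0(s,y)$, independent of $y_j$ for $s$ outside a compact subset of the interior of $I_j'$, such that for every polynomial $a$,
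\begin{equation}\label{rough}
\av{a(Z_0)}_y=\av a\,,\qquad\pa_sa(Z_0)+\div_y(a(Z_0)B_0)=0\,,
\end{equation}
and $\div_y(a(Z_0)V_0)=a'(Z_0)$ whenever $a(\pm1)=0$.
\end{lemma}

\begin{proof}
Let $\Omega=[-1,1]^2$, and let $\gamma:\R/4\Z\to\pa\Omega$ run counterclockwise with speed $2$. Define $\Phi_\sigma(r\gamma(\vartheta))=r\gamma(\vartheta+\sigma)$ for $0\le r\le1$. The area element is $2r\,dr\,d\vartheta$, so $\Phi_\sigma$ is an area-preserving bi-Lipschitz map of $\Omega$. It is jointly Lipschitz in $(\sigma,y)$, its velocity field $b$ is bounded, and $\Phi_1$ is the rotation by a right angle. Set
\[
Z_0=e_1\cdot\Phi_{-\sigma}\,,\qquad V_0=(\pa_1\Phi_\sigma)\circ\Phi_{-\sigma}\,.
\]
Then $(Z_0,V_0)=(y_1,e_1)$ at $\sigma=0$ and $(Z_0,V_0)=(y_2,e_2)$ at $\sigma=1$. For $\zeta\in C^1(\Omega)$, not required to vanish on $\pa\Omega$, the change of variables $\Phi_\sigma$ gives $\int_\Omega a(Z_0)\zeta=\int_\Omega a(y_1)\,\zeta\circ\Phi_\sigma$. It also gives
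\[
\frac d{d\sigma}\int_\Omega a(Z_0)\zeta=\int_\Omega a(Z_0)\,b\cdot\na\zeta\,,\qquad
\int_\Omega a(Z_0)V_0\cdot\na\zeta=\int_\Omega a(y_1)\pa_1(\zeta\circ\Phi_\sigma)=-\int_\Omega a'(Z_0)\zeta\,,
\]
the last equality when $a(\pm1)=0$.

Translate $\Omega$ to $[0,2]^2$, and extend $Z_0$, $b$, $V_0$ by repeated reflection in the sides, reflecting $b$ and $V_0$ as vector fields. The extensions are $4$-periodic with the stated parities, and $Z_0$ is Lipschitz. There are no boundary terms in the identities above, so they add up over the tiles.

For $s\in[\frac j3+\frac17,\frac j3+\frac16]$ use this construction in the variables $(y_j,y_{j+1})$, with $\sigma(s)$ increasing linearly from $0$ to $1$ and $B_0=\sigma'(s)b$. Between these intervals keep $Z_0,V_0$ constant in $s$ and put $B_0=0$.
\end{proof}

\begin{lemma}[\bf Smooth layers]\label{lem:cell}
Given $N=N(M)$, there are adapted $Z,B,V(s,y)$, with $Z$ even and $B,V$ odd, such that in the frame $\{h\pa_s,h\pa_{y_j}\}$ we have $Z,\na_yZ,B,V=O(1)$, and for every polynomial $a$ of degree at most $N$ with bounded coefficients:
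\begin{enumerate}[(i)]
\item $\av{a(Z)}_y=\av a+O(h^4)$;
\item $\pa_sa(Z)+\div_y(a(Z)B)\in\cS$;
\item $\div_y(a(Z)V)-a'(Z)\in\cS$ if $a(\pm1)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $[\,\cdot\,]$ denote convolution in $(s,y)$ with an even, compactly supported Gevrey mollifier at scale $h$. Put $\tilde Z=[Z_0]$, $B=[B_0]$, $V=[V_0]$. These are adapted and $O(1)$, as is $\na_y\tilde Z$. For bounded $F$ and any fixed polynomial $a$,
\begin{equation}\label{CET}
[a(Z_0)]=a(\tilde Z)+O(h^2)\,,\qquad[a(Z_0)F]=a(\tilde Z)[F]+O(h)\,.
\end{equation}
Indeed, the first difference is unchanged if we subtract from $a$ an affine function, and the second if we subtract a constant. To estimate derivatives at a point, we may thus assume that $a$ vanishes to second, respectively first, order at the value $z_0$ of $Z_0$ there. Since $|Z_0-z_0|\le Ch$ on the support of the kernel, each term then obeys the bound separately.

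By \eqref{rough} and \eqref{CET}, $c_n(s)=\av{\tilde Z^n}_y-\av{z^n}=O(h^2)$. Choose polynomials $p_n$ with $\av{lz^{l-1}p_n}=\delta_{ln}$ for $1\le l,n\le N$, and set
\[
Z=\tilde Z-\sum_{n=1}^Nc_n(s)p_n(\tilde Z)=\tilde Z+O(h^2)\,.
\]
Since $\av{l\tilde Z^{l-1}p_n(\tilde Z)}_y=\delta_{ln}+O(h^2)$, we get $\av{Z^l}_y=\av{\tilde Z^l}_y-c_l+O(h^4)$, which is (i). The estimates \eqref{CET} remain true with $Z$ in place of $\tilde Z$. Mollifying the identities of Lemma~\ref{lem:rough} and using $\pa_sO(h^2)=O(h)$ gives (ii) and (iii).
\end{proof}

\section{The layered system}\label{s:layer}

In this section we construct the profile $G$, the phases, and a correction to the mean flow. For a velocity $\hat v$ we write $\hat D_t=\pa_t+\hat v\cdot\na$ and
\[
\X_2=\{\pa_{x_i},\ h\hat D_t,\ h\pa_{y_j}\}\,.
\]

\begin{proposition}[\bf Approximate layered solution]\label{prop:layer}
There are a divergence-free, mean-zero field $\hat v$, a pressure $\hat p$, phases $\phi_j(t,x)$ with $\phi_j-x_j$ periodic, and $G,J(t,x,z)\in\R^3$ and $H(t,x,z)\in\R$, polynomial in $z$, with the following properties. Put
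\[
\xi_j=\na\phi_j\,,\qquad\hat R=\av{G\otimes G}\,,\qquad\hat\ph=\tfrac12\av{|G|^2G}\,.
\]
We have $\av G=0$, $\div G+\pa_zH=0$, and $H=J=0$ at $z=\pm1$. Functions of $(t,x)$ which are $O(A)$ in $\X_1$ are $O(A)$ in $\X_2$. In the frame $\X_2$, the functions $\hat v-v$, $\na\hat v$, $G-zk(t)$, $H$, $\xi_j-e_j$ are $O(\eta)$, $J=O(1)$, and
\begin{align}
&\hat D_t\hat v+\na\hat p+\div\hat R\approx0\,,\qquad\tfrac12\hat D_t\tr\hat R+\hat R:\na\hat v+\div\hat\ph\approx-E\,,\label{L1}\\
&\hat D_tG+G\cdot\na\hat v+\div(G\otimes G-\hat R)+\pa_z(HG+J)\approx0\,,\label{L2}\\
&J\cdot\pa_zG=O(h)\,,\label{L3}\\
&\hat D_t\phi_j\approx0\quad\text{and}\quad\xi_j\cdot G\approx0\qquad\text{for }t\in I_j\ (\mathrm{mod}\ 1)\,.\label{L4}
\end{align}
\end{proposition}

We may think of $z$ as the label of a layer, of $H$ as the mass flux across layers, and of $J$ as the stress between layers. Then \eqref{L3} says that this stress does almost no work.

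\subsection{The linear control problem}

For $\Gamma(s,z)\in\R^3$ polynomial in $z$ with $\av\Gamma=0$, define
\[
\mathcal A\Gamma=-\int_{-1}^zk\cdot\pa_s\Gamma\,dz'+\tfrac12(1-z^2)\,k'\cdot\pa_z\Gamma\,.
\]
This vanishes at $z=\pm1$, and $\av{\mathcal A\Gamma}=\pa_s\av{z\,k\cdot\Gamma}$.

\begin{lemma}[\bf Controllability]\label{lem:lin}
Let $F,g_1,g_2,g_3(s,z)$ be polynomials in $z$ with $F(s,\pm1)=0$, $\overline{\av F}=0$, and $\av{g_j}=0$. Let $\Sigma$ be a symmetric matrix and $\mathsf c\in\R^3$. Then there is $\Gamma$ with $\av\Gamma=0$ and
\begin{gather*}
\mathcal A\Gamma=F\,,\qquad e_j\cdot\Gamma=g_j\ \text{ on }I_j\,,\\
\overline{\av{z(k\otimes\Gamma+\Gamma\otimes k)}}=\Sigma\,,\qquad
\overline{\av{z^2(\tfrac12\Gamma+(k\cdot\Gamma)k)}}=\mathsf c\,.
\end{gather*}
The solution is linear in the data. If the data depend on $(t,x)$ and are $O(A)$ in $\X_1$, then so is $\Gamma$.
\end{lemma}

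\begin{proof}
Subtracting $\sum_jg_je_j$ from $\Gamma$, we may assume $g_j=0$. Let $P_n$ be the Legendre polynomials, and seek
\[
\Gamma=\sum_{n\ge1}\left(a_n(s)k+b_n(s)k'\right)P_n(z)\,.
\]
By \eqref{k}, $e_j\cdot\Gamma=0$ on $I_j$. Write $\pa_zF=\sum_{n\ge1}f_n(s)P_n$. Then $\overline{f_1}=-3\overline{\av F}=0$. By Legendre's equation, $\mathcal A\Gamma=F$ is equivalent to
\begin{equation}\label{modes}
-a_n'+\left(1-\tfrac12n(n+1)\right)|k'|^2b_n=f_n\,,\qquad n\ge1\,.
\end{equation}
For $n=1$ we integrate in $s$. For $n\ge2$ we first choose the constant $b_n$ for which the two sides have equal means, and then integrate. It remains to adjust the two moments by homogeneous solutions. Only the mode $n=1$ contributes to the first moment, and only $n=2$ to the second.

For $n=1$, the homogeneous solutions have $a_1$ constant and $b_1$ arbitrary. They contribute $\frac13\overline{2a_1k\otimes k+b_1(k\otimes k)'}$. If a symmetric matrix $\Sigma'$ is orthogonal to all of these, then $k\cdot\Sigma'k$ is constant with mean zero. So it vanishes on arcs of the three coordinate great circles, and $\Sigma'=0$.

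For $n=2$, the contribution is $\frac1{15}\overline{3a_2k+b_2k'}$. Take an interval in $I_j$ on which $k''=-c^2k$ with $c\ne0$. Let $a_2$ be supported there and put $b_2=-a_2'/(2c^2)$, which solves the homogeneous equation. Integrating by parts, the contribution is $\frac16\overline{a_2k}$. These vectors span $e_j^\perp$, and the three planes span $\R^3$.

Thus finitely many fixed Gevrey homogeneous solutions suffice. The solution operator is built from derivatives, primitives and means in $s$, multiplications by fixed Gevrey functions of $s$, and linear maps on polynomials in $z$. All of these preserve $O(A)$.
\end{proof}

\subsection{Solution to high order}

\begin{proof}[Proof of Proposition~\ref{prop:layer}]
We treat $s$ as an independent variable and work in $\X_1$. We seek $U=\su+G$ with $\av G=0$, together with $H,J,\pi,\phi_j$, as formal power series in a bookkeeping parameter $\ve$. Here $\su,\pi,\phi_j$ do not depend on $z$. The equations are
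\begin{align}
&\pa_sU+\ve\left[D_tU+U\cdot\na v+\div(U\otimes U-\ve R)+\pa_z(HU)+\na\pi\right]+\pa_zJ=0\,,\label{F1}\\
&\div U+\pa_zH=0\,,\qquad H=J=0\ \text{ at }z=\pm1\,,\label{F2}\\
&J\cdot\pa_zU=-\tfrac32\ve^2E\,(1-z^2)\,,\label{F3}\\
&\pa_s\phi_j+\ve(D_t+\su\cdot\na)\phi_j=0\,,\qquad G\cdot\na\phi_j=0\qquad(s\in I_j)\,,\label{F4}\\
&\overline\su=0\,,\qquad\overline{\av{U\otimes U}}=\tfrac19\Id+\ve R\,,\qquad\overline{\av{(\tfrac12|U|^2+\pi)U}}=\ve\ph\,.\label{F5}
\end{align}
Subscripts denote coefficients of powers of $\ve$. By \eqref{k}, the equations hold at order zero with
\[
G_0=zk\,,\qquad J_0=\tfrac12(1-z^2)k'\,,\qquad\su_0=0\,,\qquad H_0=0\,,\qquad\phi_{j,0}=x_j\,.
\]
We show by induction on $n\ge1$ that they can be solved modulo $\ve^{n+1}$, with $\phi_{j,n}$ periodic and of mean zero in $x$, and
\begin{equation}\label{sizes}
\su_n,\ G_n,\ J_n,\ \na\phi_{j,n}=O(\eta^n)\,,\quad H_n=O(\eta^{n+1})\,,\quad
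\su_n=\curl\psi_n\,,\quad\psi_n,\ \pi_{n-1}=O(\eta^{n-1})\,.
\end{equation}

\step{Step 1: The mean flow.} The mean in $z$ of \eqref{F1} at order $n$ reads
\[
\pa_s\su_n+\na\pi_{n-1}+\left[D_t\su+\su\cdot\na v+\div(\av{U\otimes U}-\ve R)\right]_{n-1}=0\,.
\]
We have the identities
\[
D_t\curl\psi=\curl\psi\cdot\na v+\curl\left(D_t\psi+(\na v)^T\psi\right),\qquad\curl\psi\cdot\na v_i=\div(\psi\times\na v_i)\,.
\]
So the bracket equals $\div\sT$ with $\sT=O(\eta^{n-1})$. Its mean in $s$ vanishes by \eqref{F5} at order $n-1$, so we may assume $\overline\sT=0$. Set $\pi_{n-1}=-\Delta^{-1}\div\div\sT$, and let $\psi_n$ be the mean-zero primitive in $s$ of $\curl\Delta^{-1}\div\sT$. The equation then holds, and Lemma~\ref{lem:CZ}(i) gives the bounds.

\step{Step 2: The phases.} The first equation in \eqref{F4} prescribes
\[
\pa_s\phi_{j,n}=-\left[(D_t+\su\cdot\na)\phi_j\right]_{n-1}\qquad\text{on }I_j\,.
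\]
The right side has mean zero in $x$. Its gradient is $O(\eta^n)$, because $\na D_t=(D_t+(\na v)^T)\na$. We integrate from $s=j/3$, and multiply by a Gevrey cutoff equal to $1$ on $I_j$ and supported in a slightly larger arc.

\step{Step 3: The compatibility condition.} Put $G_n=0$ for the moment. Define $J_n$ by integrating \eqref{F1} from $z=-1$; it vanishes at $z=1$ by Step 1. Let $F$ be the coefficient of $\ve^n$ in $J\cdot\pa_zU+\frac32\ve^2E(1-z^2)$. Then $F=O(\eta^n)$ and $F=0$ at $z=\pm1$. Multiply \eqref{F1} by $U$, use \eqref{F2}, and average in $z$ and $s$. Modulo $\ve^{n+1}$ this gives
\[
\overline{\av{J\cdot\pa_zU}}=\ve\left[\tfrac12D_t\overline{\av{|U|^2}}+\overline{\av{U\otimes U}}:\na v+\div\overline{\av{(\tfrac12|U|^2+\pi)U}}-\ve\,\overline\su\cdot\div R\right].
\]
Because of the prefactor $\ve$, we only need \eqref{F5} modulo $\ve^n$ to evaluate the right side. By \eqref{rel} it equals $\ve^2(\frac12D_t\tr R+R:\na v+\div\ph)=-\ve^2E$. Since $\av{1-z^2}=\frac23$, we conclude that $\overline{\av F}=0$.

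\step{Step 4: The profile.} Replacing $G_n=0$ by $G_n=\Gamma$ adds $-\int_{-1}^z\pa_s\Gamma$ to $J_n$, and hence adds $\mathcal A\Gamma$ to $F$. At order $n$, it adds $e_j\cdot\Gamma$ to $G\cdot\na\phi_j$. It also adds the two moments of Lemma~\ref{lem:lin} to the last two left sides in \eqref{F5}. All other terms of order $n$ in these equations are known and are $O(\eta^n)$; note that $\pi_n$ does not occur, as $\av{U_0}=0$. Lemma~\ref{lem:lin} therefore provides $G_n=O(\eta^n)$ for which \eqref{F3}--\eqref{F5} hold at order $n$. Setting $H_n=-\int_{-1}^z\div G_n$ completes the induction.

\step{Step 5: Truncation.} Stop at $n=M$ and set $\ve=1$. Then \eqref{F2} holds exactly. By \eqref{sizes}, the errors in \eqref{F1}, \eqref{F3}, \eqref{F4} are $O(L\eta^M)$. For the phase equation we use here that $\phi_{j,M}=O(L\eta^M)$, by Lemma~\ref{lem:CZ}(ii).

Now evaluate at $s=t$, and put $\hat v=v+\su$ and $\hat p=p+\pi$. The operator $\hat D_t$ corresponds to $\pa_s+D_t+\su\cdot\na$, so Lemma~\ref{lem:calc}(ii) transfers all bounds to $\X_2$. The mean in $z$ of \eqref{F1}, added to the first equation of \eqref{rel}, gives the first part of \eqref{L1}. The remainder of \eqref{F1} is \eqref{L2}. Next, \eqref{F3} and \eqref{hyp} give \eqref{L3}, and \eqref{F4} gives \eqref{L4}. Finally, multiply \eqref{L2} by $G$ and average in $z$. Since $\av{J\cdot\pa_zG}\approx-E$, this gives the second part of \eqref{L1}.
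\end{proof}

\section{Velocity increment}\label{s:vel}

\subsection{Profiles}

A \emph{profile} is an adapted function $F(t,x,y)$. We estimate profiles, and understand $\cS$, in the frame $\X_2$. The corresponding function on space-time is
\[
F^\sharp(t,x)=F(t,x,\lambda\phi(t,x))\,,\qquad \phi=(\phi_1,\phi_2,\phi_3)\,,
\]
which is periodic because $\lambda L\in4\Z$. Put $\na_\xi=\sum_j\xi_j\pa_{y_j}$ and $\bna=\na_x+\lambda\na_\xi$. Define $\div_\xi,\Delta_\xi$ from $\na_\xi$, and $\bdiv,\bcurl$ from $\bna$. The components of $\bna$ commute, $\av{\bna F}_y=\na\av F_y$, and
\begin{equation}\label{sharp}
\na F^\sharp=(\bna F)^\sharp\,,\qquad\hat D_tF^\sharp=\Big(\hat D_tF+\lambda\sum_j(\hat D_t\phi_j)\pa_{y_j}F\Big)^\sharp\,.
\end{equation}
For a profile, $\pa_{y_j}F=\chi_j(t)\pa_{y_j}F$, where $\chi_j$ is a Gevrey cutoff equal to $1$ on $I_j'$ and supported in $I_j$. So \emph{a coefficient of $\pa_{y_j}$ needs to be estimated only for $t\in I_j$}. For example, by \eqref{L4} the sum in \eqref{sharp} is $\approx0$ when $F=O(1)$.

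\subsection{Definition of the increment}

Take $Z,B,V$ from Lemma~\ref{lem:cell} at $s=t$, with $N$ at least three times the degrees of $G,H,J$. We abbreviate $G(t,x,Z(t,y))$ to $G(Z)$, and $\pa_zG$ to $G_z$. By linearity, Lemma~\ref{lem:cell} also applies to polynomials whose coefficients are $O(1)$ functions of $(t,x)$, with $\pa_s$ acting on $Z$ only.

Let $\xi^j=e_j+O(\eta)$ be the basis dual to $\xi_j$, and set
\[
W=G(Z)\,,\qquad Y=B+H(Z)V\,,\qquad W'=\sum_jY_j\xi^j\,,\qquad w_0=W-\av W_y+h^2W'\,.
\]
Then $W$ is even, $W'$ is odd, $\av W_y=O(h^4)$, and $\av{w_0}_y=0$. By \eqref{L4}, $\div_\xi W\approx0$. Therefore
\[
\bdiv w_0=(\div G)(Z)+\div_yY+O(h^2)\in\cS\,,
\]
where we used $\div G=-H_z$, Lemma~\ref{lem:cell}(ii) with $a=1$, and Lemma~\ref{lem:cell}(iii) with $a=H$. Lemma~\ref{lem:div}(ii) now gives a profile $w$, which is $\bcurl$ of a profile, such that
\begin{equation}\label{w}
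\av w_y=0\,,\qquad w=W+h^2W'+O(h^3)\,.
\end{equation}
We define
\[
v'=\hat v+w^\sharp\,,\qquad p'=\hat p\,.
\]
The field $v'$ is divergence-free and has mean zero.

\subsection{Estimates for the increment}

From \eqref{w} and \eqref{L4} we obtain
\begin{equation}\label{west}
\lambda\,\xi_j\cdot w=Y_j+O(h)\ \text{ for }t\in I_j\,,\qquad
\bna w=\lambda\,G_z(Z)\otimes\na_\xi Z+O(h^{-1})\,.
\end{equation}
By \eqref{sharp}, the elements of $\X_3$ act on profiles as the components of $h^3\bna$ and as
\[
h^2\hat D_t+h^2w\cdot\na_x+\sum_j\chi_j\left(\hat D_t\phi_j+\xi_j\cdot w\right)\pa_{y_j}\,.
\]
By \eqref{L4} and \eqref{west}, these are combinations of elements of $\X_2$ with adapted $O(1)$ coefficients. Lemma~\ref{lem:calc}(ii) gives
\begin{equation}\label{transfer}
F=O(A)\ \text{ in }\X_2\quad\Longrightarrow\quad F^\sharp=O(A)\ \text{ in }\X_3\,.
\end{equation}
This proves the first two bounds in \eqref{goal}, as well as the comparison of frames stated after it.

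Finally, the terms of order $h^2$ in $w\otimes w$ and $|w|^2w$ are odd. So Lemma~\ref{lem:cell}(i) yields
\begin{equation}\label{moments}
\av{w\otimes w}_y=\hat R+O(h^3)\,,\qquad\tfrac12\av{|w|^2w}_y=\hat\ph+O(h^3)\,.
\end{equation}

\section{Error estimates}\label{s:err}

\subsection{The new stress}

Adding $w^\sharp$ to the momentum equation in \eqref{L1} produces the profile
\[
\mathcal M=\hat D_tw+w\cdot\na\hat v+\bdiv(w\otimes w-\hat R)\,,\qquad\av{\mathcal M}_y=\div\left(\av{w\otimes w}_y-\hat R\right).
\]
By \eqref{w} and \eqref{west}, the following identities hold modulo $\cS$:
\begin{align*}
\mathcal M&\equiv\left(\hat D_tG+G\cdot\na\hat v+\div(G\otimes G-\hat R)\right)(Z)+G_z(Z)\pa_tZ+\sum_j\pa_{y_j}\big(G(Z)(B_j+H(Z)V_j)\big)\\
&\equiv\left(\hat D_tG+G\cdot\na\hat v+\div(G\otimes G-\hat R)+\pa_z(HG)\right)(Z)\\
&\equiv-J_z(Z)\,.
\end{align*}
The second line uses Lemma~\ref{lem:cell}(ii) with $a=G$ and (iii) with $a=HG$. The third is \eqref{L2}.

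To invert the divergence on the right side, let
\[
\mathcal G=\Delta_y^{-1}\sum_{n=0}^{m-1}\left((\Delta_y-\Delta_\xi)\Delta_y^{-1}\right)^n\,.
\]
This scalar operator preserves parity and adaptedness, and it commutes with multiplication by functions of $(t,x)$. By Lemma~\ref{lem:CZ}(iii), $\na_y\mathcal G$ preserves $O(A)$, and $\Delta_\xi\mathcal GF=F-\av F_y+O(h)$ for $F=O(1)$. Define
\[
\Theta=\mathcal G\big(J_z(Z)\big)\,,\qquad S=\na_\xi\Theta+(\na_\xi\Theta)^T-(\div_\xi\Theta)\,\Id\,.
\]
Then $S$ is symmetric, odd, and $O(1)$. Since $\av{J_z(Z)}_y=O(h^4)$,
\begin{equation}\label{Theta}
\div_\xi S=\Delta_\xi\Theta=J_z(Z)+O(h)\,.
\end{equation}
Hence $\mathcal M+\bdiv(h^2S)\in\cS$. By Lemma~\ref{lem:div}(i) there is a symmetric $\sT=O(h^3)$ with $\av\sT_y=0$ and $\bdiv\sT\approx\mathcal M-\av{\mathcal M}_y+\bdiv(h^2S)$. Set
\[
R_*=h^2S-\sT+\hat R-\av{w\otimes w}_y\,.
\]
Using \eqref{moments}, we obtain
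\begin{equation}\label{Rstar}
\mathcal M+\bdiv R_*\approx0\,,\qquad\av{R_*+w\otimes w}_y=\hat R\,,\qquad R_*=h^2S+O(h^3)\,.
\end{equation}

\subsection{The new current}

The profile to be written as a divergence in the energy equation is
\[
\mathcal E=\tfrac12(\hat D_t+w\cdot\bna)\tr R_*+R_*:(\na\hat v+\bna w)+E\,.
\]
A term-by-term estimate only gives $\mathcal E=O(1)$. The next lemma contains the cancellation on which the scheme rests.

\begin{lemma}[\bf The new stress does almost no work]\label{lem:work}
We have $\mathcal E=O(h)$.
\end{lemma}

\begin{proof}
By \eqref{west}, the operator $\hat D_t+w\cdot\bna$ costs $h^{-1}$ on profiles. Also $R_*=O(h^2)$ and $E=O(h)$. So \eqref{west} and \eqref{Rstar} give
\[
\mathcal E=S:\left(G_z(Z)\otimes\na_\xi Z\right)+O(h)\,.
\]
By \eqref{L4}, the operator $G_z(Z)\cdot\na_\xi$ maps $O(1)$ profiles to profiles $\approx0$. This disposes of the last two terms in $S$, and leaves
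\begin{equation}\label{Ered}
\mathcal E=G_z(Z)\cdot(\na_\xi Z\cdot\na_\xi)\Theta+O(h)\,.
\end{equation}
The following two cases cover all times.

\step{Case 1: One phase.} Suppose $t\notin I_{j+1}'\cup I_{j+2}'$, so that profiles depend on $y$ only through $y_j$. By \eqref{Theta} and Lemma~\ref{lem:cell}(iii),
\[
\pa_{y_j}\left(|\xi_j|^2\pa_{y_j}\Theta-J(Z)V_j\right)\in\cS\,.
\]
The expression in parentheses is odd, so it has mean zero and is therefore $O(h)$. Thus \eqref{Ered} equals $(J\cdot G_z)(Z)\,V_j\,\pa_{y_j}Z+O(h)$, which is $O(h)$ by \eqref{L3}.

\step{Case 2: Two phases.} Suppose $t\in I_j\cap I_{j+1}$, and let $l=j+2$. By \eqref{L4} and \eqref{k}, $G\approx g\,\xi^l$, where $g=\xi_l\cdot G=z+O(\eta)$. By \eqref{L3}, the polynomial $J^\parallel=\xi^l\cdot J$ satisfies $J^\parallel=(1-g_z)J^\parallel+O(h)$. Iterating $m$ times gives $J^\parallel=O(h)$. Hence
\[
\xi^l\cdot\pa_{y_i}\Theta=\pa_{y_i}\mathcal G\big(J^\parallel_z(Z)\big)=O(h)
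\]
for all $i$, and \eqref{Ered} is again $O(h)$.
\end{proof}

The mean of $\mathcal E$ requires a separate argument. By \eqref{Rstar}, $R_*:\bna w\approx\bdiv(R_*w)+w\cdot\mathcal M$. Expanding $w\cdot\mathcal M$ and using $\bdiv w=0$, we find
\[
\mathcal E\approx\tfrac12\hat D_t\tr(R_*+w\otimes w)+(R_*+w\otimes w):\na\hat v+\bdiv\mathcal F-w\cdot\div\hat R+E\,,
\]
where $\mathcal F=\frac12(|w|^2+\tr R_*)w+R_*w$. Take the mean in $y$, and use \eqref{Rstar}, \eqref{w}, and \eqref{L1}. This gives
\[
\av{\mathcal E}_y\approx\div\left(\av{\mathcal F}_y-\hat\ph\right).
\]
Since $S$ is odd and $W$ is even, \eqref{moments} shows that $\av{\mathcal F}_y-\hat\ph=O(h^3)$. By Lemmas~\ref{lem:work} and \ref{lem:div}(i), there is a vector profile $\sT'=O(h^3)$ with $\bdiv\sT'\approx\mathcal E-\av{\mathcal E}_y$. Therefore
\begin{equation}\label{phistar}
\ph_*:=\hat\ph-\av{\mathcal F}_y-\sT'=O(h^3)\,,\qquad\mathcal E+\bdiv\ph_*\approx0\,.
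\end{equation}

\subsection{Removal of the negligible errors}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We work in $\X_3$. By \eqref{L1}, \eqref{sharp}, \eqref{transfer}, \eqref{Rstar}, and \eqref{phistar}, the tuple $(v',p',R_*^\sharp,\ph_*^\sharp)$ satisfies \eqref{goal}, and it solves \eqref{rel} up to errors $\approx0$. Since $h^2\na v'=O(1)$, Lemma~\ref{lem:CZ} applies in $\X_3$. It shows that $\na\Delta^{-1}$ maps errors $\approx0$ to errors $\approx0$.

The error $f$ in the momentum equation has mean zero in $x$, because $v'$ does. Put $\Theta'=\Delta^{-1}f$, and subtract $\na\Theta'+(\na\Theta')^T-(\div\Theta')\Id\approx0$ from the stress. The momentum equation is now exact, and the error $g$ in the energy equation is still $\approx0$.

By \eqref{cons}, and because $E$ has space-time mean zero, $g$ has space-time mean zero. Let $g_0(t)$ be its spatial mean. Since $\div v'=0$, the $n$-th derivative of $g_0$ is the spatial mean of $(\pa_t+v'\cdot\na)^ng$. So $c(t)=\int_0^tg_0$ is periodic and $c\approx0$. Subtract $\frac23c(t)\Id$ from the stress and $\na\Delta^{-1}g$ from the current. The resulting tuple $(v',p',R',\ph')$ solves \eqref{rel} exactly.

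Every loss in the symbol $\approx$ came from a number of factors of $h^{-1}$ or of the periods that is independent of $M$. Choosing $M$ large in terms of $m$ makes all terms $\approx0$ of size $O(h^4)$, so \eqref{goal} holds. As explained in subsection~\ref{ss:conv}, this gives the stated bounds. Apart from the integral defining $c$, every operation is local in $t$, which gives the locality statement.
\end{proof}

\appendix
\section{Appendix and toolkit}\label{s:app}

We keep the conventions of subsection~\ref{ss:conv}. All frames have a bounded number of elements.

\subsection{Products and changes of frame}

\begin{lemma}[\bf Calculus in a frame]\label{lem:calc}
Let $\X$ be a frame of vector fields.
\begin{enumerate}[(i)]
\item We have $O(A)O(A')=O(AA')$, $XO(A)=O(A)$ for $X\in\X$, and $(\Id+O(\eta))^{-1}=\Id+O(\eta)$.
\item Suppose each element of a frame $\mathcal Y$ has the form $c_0+\sum_ic_iX_i$, with $X_i\in\X$ and coefficients, possibly matrix-valued, which are $O(1)$ in $\X$. Then $F=O(A)$ in $\X$ implies $F=O(A)$ in $\mathcal Y$.
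\end{enumerate}
\end{lemma}

\begin{proof}
By the Leibniz rule, the norm $\sum_n\rho^n(n!)^{-2}\max_{|I|=n}\|X_IF\|_\infty$ is submultiplicative. Taking $\rho=(2K)^{-1}$ gives the claims on products and, by a Neumann series, on inverses. The claim on derivatives follows from $(n+1)^2\le4^n$.

For (ii), a word of length $n$ in $\mathcal Y$ applied to $F$ is a sum of products
\[
(X_{I_1}c)\cdots(X_{I_n}c)\,X_{I_0}F\,,\qquad\sum_j|I_j|\le n\,,
\]
where $c$ stands for various coefficients. Give such a product the weight $\prod_j(|I_j|!)^2$. It is bounded by $AK^{2n+1}$ times its weight. One more element of $\mathcal Y$ multiplies the total weight by at most $C\sum_j(|I_j|+1)^2\le C(2n+1)^2$. So the total weight is at most $C^n(n!)^2$.
\end{proof}

\subsection{Nonlocal operators}

\begin{lemma}[\bf Singular integrals]\label{lem:CZ}
Consider a frame $\{r\pa_i,\tau D_t\}$, possibly with $\pa_s$ adjoined. Assume that $\div v=0$, that $\tau\na v=O(1)$, and that the spatial period satisfies $1\le L/r\le\eta^{-C(m)}$.
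\begin{enumerate}[(i)]
\item The operator $\na^2\Delta^{-1}$ preserves $O(A)$.
\item If $\psi$ has mean zero in $x$ and $\na\psi=O(A)$, then $\psi=O(LA)$.
\item In $\X_2$, the operators $\Delta_y^{-1}$, $\na_y\Delta_y^{-1}$, $\na_y^2\Delta_y^{-1}$ preserve $O(A)$. In particular $\na_y\Delta_y^{-1}$ maps $\cS$ into $O(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) it suffices to treat $\mathbb Q=\na\Delta^{-1}\div$ and $\mathbb P=\Id-\mathbb Q$. The operator $D_t-\na v$ preserves divergence-free fields, and $D_t+(\na v)^T$ preserves gradients. Hence
\[
[D_t,\mathbb P]=-[D_t,\mathbb Q]=\mathbb Q(\na v)\mathbb P+\mathbb P(\na v)^T\mathbb Q\,.
\]
The other elements of the frame commute with $\mathbb P$. So for $|I|=n$, the function $X_I\mathbb PF$ is a sum of terms
\[
\pm\mathbb T_0(X_{I_1}\tau\na v)\mathbb T_1\cdots(X_{I_l}\tau\na v)\mathbb T_lX_{I_0}F\,,\qquad l+\sum_j|I_j|=n\,,
\]
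with $\mathbb T_j\in\{\mathbb P,\mathbb Q\}$ and some matrices transposed. With weights as in Lemma~\ref{lem:calc}, one more derivative multiplies the total weight by at most $2(l+1)+\sum_j(|I_j|+1)^2\le3(n+1)^2$. The total weight is thus at most $3^n(n!)^2$.

Take $p=\log\eta^{-1}$ and use the normalized measure on the torus. Each $\mathbb T_j$ has norm at most $Cp$ on $L^p$, so $\|X_I\mathbb PF\|_p\le AK^{n+1}(n!)^2$. We conclude by the Sobolev inequality
\[
\|g\|_\infty\le C(L/r)^{3/p}\left(\|g\|_p+\|r\na g\|_p\right),\qquad(L/r)^{3/p}\le e^{3C(m)}\,.
\]

For (ii), each $X_I\psi$ has mean zero, so $\|X_I\psi\|_\infty\le CL\|\na X_I\psi\|_\infty$. Since $\na D_t=(D_t+(\na v)^T)\na$, Lemma~\ref{lem:calc}(ii) bounds the right side.

In (iii) the operators commute with the frame. We apply the $L^p$ bound in $y$ and the same Sobolev inequality with $r=h$.
\end{proof}

\subsection{Inversion of the divergence}

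We use the notation of section~\ref{s:vel}.

\begin{lemma}[\bf Inverse divergence and divergence corrector]\label{lem:div}\leavevmode
\begin{enumerate}[(i)]
\item If $F\in\cS$ is a scalar (respectively, vector) profile, there is a vector (respectively, symmetric tensor) profile $\sT=O(h^3)$ with $\av\sT_y=0$ and $\bdiv\sT\approx F-\av F_y$.
\item If $F=O(1)$ is a vector profile with $\av F_y=0$ and $\bdiv F\in\cS$, there is a profile $\psi$ with $\av\psi_y=0$ and $\bcurl\psi=F+O(h^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), put $\Theta=\Delta_y^{-1}F$. Let $\mathcal RF=\na_y\Theta$ in the scalar case, and $\mathcal RF=\na_y\Theta+(\na_y\Theta)^T-(\div_y\Theta)\Id$ in the vector case. Then $\mathcal RF=O(h)$ by Lemma~\ref{lem:CZ}(iii), and
\[
\bdiv(h^2\mathcal RF)-(F-\av F_y)=h^2\div_x\mathcal RF+(\div_\xi-\div_y)\mathcal RF\,.
\]
Since $\xi_j-e_j=O(\eta)$, the right side lies in $\eta\cS$, and it has mean zero in $y$. Iterating $M$ times proves (i).

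For (ii), suppose $F=O(A)$, and put $\tilde F=F+h^2\bcurl(\curl_y\Delta_y^{-1}F)$. Then $\av{\tilde F}_y=0$ and $\bdiv\tilde F=\bdiv F$. Moreover,
\[
\tilde F=\na_y\Delta_y^{-1}\div_yF+O(\eta A)\,,\qquad
\div_yF=h^2\bdiv F-h^2\div_xF-(\div_\xi-\div_y)F\,.
\]
So $\tilde F=O(\eta A+h^3)$ by Lemma~\ref{lem:CZ}(iii). After $3m$ iterations the remainder is $O(h^3)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACM} G. Alberti, G. Crippa, and A. Mazzucato. Exponential self-similar mixing by incompressible flows. \emph{J. Amer. Math. Soc.} 32, 2019.
\bibitem{Br} Y. Brenier. Homogeneous hydrostatic flows with convex velocity profiles. \emph{Nonlinearity} 12, 1999.
\bibitem{BDSV} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi Jr., and V. Vicol. Onsager's conjecture for admissible weak solutions. \emph{Comm. Pure Appl. Math.} 72, 2019.
\bibitem{CL} A. Cheskidov and X. Luo. Sharp nonuniqueness for the Navier--Stokes equations. \emph{Invent. Math.} 229, 2022.
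\bibitem{CET} P. Constantin, W. E, and E. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} 165, 1994.
\bibitem{Co} J.-M. Coron. Global asymptotic stabilization for controllable systems without drift. \emph{Math. Control Signals Systems} 5, 1992.
\bibitem{DK} C. De Lellis and H. Kwon. On nonuniqueness of H\"older continuous globally dissipative Euler flows. \emph{Anal. PDE} 15, 2022.
\bibitem{DS10} C. De Lellis and L. Sz\'ekelyhidi Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.} 195, 2010.
\bibitem{DS13} C. De Lellis and L. Sz\'ekelyhidi Jr. Dissipative continuous Euler flows. \emph{Invent. Math.} 193, 2013.
\bibitem{De} N. Depauw. Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan. \emph{C. R. Math. Acad. Sci. Paris} 337, 2003.
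\bibitem{DDII} L. De Rosa, T. Drivas, M. Inversi, and P. Isett. Intermittency and dissipation regularity in turbulence. arXiv:2502.10032.
\bibitem{DR} J. Duchon and R. Robert. Inertial energy dissipation for weak solutions of incompressible Euler and Navier--Stokes equations. \emph{Nonlinearity} 13, 2000.
\bibitem{GKN24} V. Giri, H. Kwon, and M. Novack. A wavelet-inspired $L^3$-based convex integration framework for the Euler equations. \emph{Ann. PDE} 10, 2024.
\bibitem{GKN26} V. Giri, H. Kwon, and M. Novack. The $L^3$-based strong Onsager theorem. \emph{Ann. of Math.} 204, 2026.
\bibitem{GR} V. Giri and R.-O. Radu. The Onsager conjecture in 2D: a Newton--Nash iteration. \emph{Invent. Math.} 238, 2024.
\bibitem{Is17} P. Isett. \emph{H\"older continuous Euler flows in three dimensions with compact support in time}. Annals of Mathematics Studies 196, 2017.
\bibitem{Is18} P. Isett. A proof of Onsager's conjecture. \emph{Ann. of Math.} 188, 2018.
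\bibitem{Is22} P. Isett. Nonuniqueness and existence of continuous, globally dissipative Euler flows. \emph{Arch. Ration. Mech. Anal.} 244, 2022.
\bibitem{Is23} P. Isett. Regularity in time along the coarse scale flow for the incompressible Euler equations. \emph{Trans. Amer. Math. Soc.} 376, 2023.
\bibitem{Is24} P. Isett. On the endpoint regularity in Onsager's conjecture. \emph{Anal. PDE} 17, 2024.
\bibitem{MQ} S. Mao and P. Qu. An Onsager-type theorem for the compressible Euler equations. arXiv:2610.41499.
\bibitem{NV} M. Novack and V. Vicol. An intermittent Onsager theorem. \emph{Invent. Math.} 233, 2023.
\bibitem{On} L. Onsager. Statistical hydrodynamics. \emph{Nuovo Cimento} 6, Supplemento 2, 1949.
\end{thebibliography}

\end{document}
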